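# Maximal functions of convex bodies below the exponent 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>1$, the $L^p$ norm of the Hardy–Littlewood maximal operator of an arbitrary symmetric convex body in $\mathbb R^n$ is $n^{o(1)}$. It is bounded independently of $n$ for all unconditional bodies and for all bodies whose symmetry group acts irreducibly.

## 1. Results

Let $\mu$ be a log-concave probability density on $\mathbb R^n$ with barycentre $0$, and let $Z\sim\mu$. Put
$$T_tf(x)=\mathbb Ef(x-tZ),\qquad M_\mu f=\sup_{t>0}T_t|f|.$$
If $\mu$ is uniform on a symmetric convex body, $M_\mu$ is the maximal operator of that body.

**Known results.** Bourgain [2, 3] and Carbery [6] proved in 1986 that, for symmetric convex bodies, $\|M_\mu\|_{p\to p}\le C_p$ when $p>3/2$. Dimension-free bounds for all $p>1$ are known only for special families:

- Euclidean balls (Stein; see [18]);
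- $\ell^q$ balls with $q<\infty$, and more generally bodies with bounded hyperplane projections in isotropic position (Müller [14]);
- cubes (Bourgain [4]; a new proof and the discrete analogue were recently given by Mirek, Szarek and Wróbel [13]);
- products of Euclidean balls (Sommer [15]).

See [8] for a survey. For a general body and $1<p<3/2$, the best bound I know of is polynomial, namely $C_{p,\varepsilon}n^{3/p-2+\varepsilon}$. It follows by interpolating the Bourgain–Carbery theorem with the weak $(1,1)$ bound $Cn\log n$ of Stein and Strömberg [18]. The recent weak-type improvement [16] concerns Euclidean balls.

We show that no positive power of the dimension is needed, for any $p>1$.

**Theorem 1.** For all $p>1$ and $\varepsilon>0$ there is $C_{p,\varepsilon}$ such that, for every $n$ and every $\mu$ as above,
$$\|M_\mu\|_{p\to p}\le C_{p,\varepsilon}\,n^{\varepsilon}.$$

The weak $(1,1)$ analogue is false, since the constant for the cube is at least $cn^{1/4}$ [9].

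Let $\Gamma=\{\gamma\in GL_n:\gamma Z\sim Z\}$ be the symmetry group of $\mu$.

**Theorem 2.** Suppose that either

(a) $\Gamma$ contains hyperplane reflections whose $(-1)$-eigenvectors span $\mathbb R^n$, or

(b) $\Gamma$ acts irreducibly on $\mathbb R^n$.

Then $\|M_\mu\|_{p\to p}\le C_p$ for every $p>1$, where $C_p$ depends only on $p$.

Case (a) covers every unconditional convex body, as well as simplices and products of balls. Case (b) covers the unit ball of every unitarily invariant matrix norm, including all Schatten norms. I do not prove the conjecture that $n^\varepsilon$ can be removed for all convex bodies.

**Method.** The starting point is Bourgain's idea in [4]. At frequency $R$ one may lose $R^\varepsilon$. This leaves room to localize to narrow cones around subspaces, to discard $L^2$ errors of size $R^{-N}$, and to work with positive functions that are stable under small translations.

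In [4] the subspaces are coordinate subspaces, and the product structure of the cube is essential. Here the subspaces are chosen from the Fisher information matrix of the *function*. The product structure is replaced by convexity of entropy under optimal transport.

## 2. Tools

After a linear change of variables, $\operatorname{Cov}Z=\mathrm{Id}$, and then $\Gamma\subset O(n)$. For a subspace $E$, write $P_E$ for the orthogonal projection and $\Delta_E$ for the Laplacian along $E$. Let $G^E_\sigma$ be the Gaussian convolution with symbol $e^{-\sigma^2|P_E\xi|^2/2}$, and let $G_\sigma=G_\sigma^{\mathbb R^n}$. Relative entropy is denoted by $\mathrm{KL}$ and mutual information by $I$.

For a unit vector $\theta$, the density $w$ of $\theta\cdot Z$ is unimodal and at most $Ce^{-c|x|}$ [5]. Thus $w$ and $xw$ have bounded variation. With $m(\xi)=\mathbb Ee^{-i\xi\cdot Z}$, this gives the estimates of [2]:
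$$|m(\xi)|\le \frac C{|\xi|},\qquad |m(\xi)-1|\le|\xi|,\qquad |\xi\cdot\nabla m(\xi)|\le C,\qquad \mathbb E|\xi\cdot Z|^r\le C_r|\xi|^r. \tag{1}$$

We use two theorems on log-concave measures. The second is needed only for Theorem 2(b).

- **Klartag [10].** If $X$ is log-concave in $\mathbb R^k$ with covariance $\lambda\,\mathrm{Id}$, then $\operatorname{Var}w(X)\le C\lambda\log(2k)\,\mathbb E|\nabla w(X)|^2$ for all smooth $w$.
- **Klartag–Lehec [11]**, in its equivalent functional form [5]. A log-concave density on $\mathbb R^n$ with covariance $\mathrm{Id}$ is bounded by $C^n$.

Call a random vector $\varphi$ *$K$-subgaussian* under $P$ if $\mathbb E_Pe^{\theta\cdot\varphi}\le e^{K^2|\theta|^2/2}$ for all $\theta$. The variational formula for relative entropy gives, for every probability measure $Q$,
$$|\mathbb E_Q\varphi|^2\le 2K^2\,\mathrm{KL}(Q\|P). \tag{2}$$
We also use the elementary inequality
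$$\Big\|\sup_{1\le t\le2}|w_t|\Big\|_2^2\le\|w_1\|_2^2+2\int_1^2\|w_t\|_2\,\|\partial_tw_t\|_2\,dt. \tag{3}$$

The first lemma is the known convexity of entropy along generalized geodesics [12], [1, §9.4].

**Lemma 1.** Let $B_i$ be the Brenier map from $\mu$ to $\nu_i$, where $\mathrm{KL}(\nu_i\|\mu)<\infty$. If $B=\sum\lambda_iB_i$ is a finite convex combination, then
$$\mathrm{KL}(B_\#\mu\|\mu)\le\sum\lambda_i\,\mathrm{KL}(\nu_i\|\mu).$$

*Proof.* Write $\mu=e^{-V}$. By McCann's change of variables formula, for $\mu$-a.e. $z$,
$$\log\frac{dB_\#\mu}{d\mu}(B(z))=V(B(z))-V(z)-\log\det\nabla B(z).$$
The same holds for each $B_i$. The matrices $\nabla B_i$ are positive definite, and both $V$ and $-\log\det$ are convex. Integrate against $\mu$. ∎

The second lemma is a version of Carbery's almost orthogonality principle [6]. Let $M^{\rm loc}f=\sup_{1\le t\le2}T_t|f|$.

**Lemma 2.** If $1<p_0<p<2$ and $\|M^{\rm loc}\|_{p_0\to p_0}\le\beta$ with $\beta\ge1$, then $\|M_\mu\|_{p\to p}\le C_{p_0,p}\,\beta$.

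*Proof.* Put $S_k=G_{2^{k-1}}-G_{2^k}$. By Stein's semigroup theorems [17], the operators $\sup_k|G_{2^k}f|$ and $(\sum_k|S_kf|^2)^{1/2}$ have dimension-free bounds on $L^r$ for $1<r<\infty$. Define
$$M_kf=\sup_{1\le t\le2}T_{2^kt}|f|+G_{2^k}|f|.$$
Restrict $k$ to a finite set, and let $\beta'\in[1,\infty)$ be the norm of $\max_kM_k$ on $L^p$.

The map $(f_k)\mapsto(M_kf_k)$ has norm at most $2\beta$ on $L^{p_0}(\ell^{p_0})$. By positivity, it has norm at most $\beta'$ on $L^p(\ell^\infty)$. Linearize and interpolate with $\theta=p_0/2$. The map then has norm at most $(2\beta)^\theta(\beta')^{1-\theta}$ on $L^r(\ell^2)$, where $1/r=\theta/p_0+(1-\theta)/p$, so that $r<p$. Hence
$$R_lf=\Big(\sum_k\sup_{1\le t\le 2}|(T_{2^kt}-G_{2^k})S_{k+l}f|^2\Big)^{1/2}$$
has norm at most $C\beta^\theta(\beta')^{1-\theta}$ on $L^r$.

Put $w_{k,t}=(T_{2^kt}-G_{2^k})S_{k+l}f$. Plancherel's theorem and (1) give
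$$\sum_k\|w_{k,t}\|_2^2\le C2^{-|l|}\|f\|_2^2,\qquad \sum_k\|\partial_tw_{k,t}\|_2^2\le C\|f\|_2^2.$$
By (3), $\|R_l\|_{2\to2}\le C2^{-|l|/4}$.

For $f\ge0$ we have $\max_kM_kf\le2\sup_kG_{2^k}f+\sum_{l\in\mathbb Z}R_lf$. Interpolating between $L^r$ and $L^2$ and summing in $l$ gives $\beta'\le C\beta^\theta(\beta')^{1-\theta}$. Thus $\beta'\le C\beta$, uniformly in the finite set. ∎

## 3. Reduction to a conical estimate

Fix $\varepsilon\le1/20$ with $1/\varepsilon\in\mathbb N$. From now on, implied constants depend only on $\varepsilon$. Fix a set $A$ with $0<|A|<\infty$ and a parameter $\Lambda$ that is large in terms of $\varepsilon$.

In the *general case* (Theorem 1) we also require $\Lambda\ge n$. In the *symmetric cases* (Theorem 2) we assume no relation between $\Lambda$ and $n$.

Define
$$\|w\|_*=\sup_{|\Omega|\le\Lambda|A|}\frac1{|A|}\int_\Omega|w|.$$
This norm is monotone and translation invariant, and
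$$\|w\|_*\le\min\Big\{\frac{\|w\|_1}{|A|},\ \frac{\Lambda^{1/2}\|w\|_2}{|A|^{1/2}},\ \Lambda\|w\|_\infty\Big\}. \tag{4}$$
Put
$$f=1_A+\Lambda^{-1},\qquad \Phi(s)=\|M^{\rm loc}G_sf\|_*\le2\Lambda\quad(s\ge0).$$
For every probability measure $\nu$, Minkowski's inequality gives
$$\|M^{\rm loc}(\nu*G_sf)\|_*\le\Phi(s). \tag{5}$$
In particular, $\Phi$ is nonincreasing.

**Proposition 3.** $\Phi(0)\lesssim\Lambda^{7\varepsilon}$.

*Deduction of Theorems 1 and 2.* Let $\bar n=n$ in the general case and $\bar n=1$ in the symmetric cases. Given $0<\alpha<1$, take $\Lambda=\Lambda_0\bar n\alpha^{-2}$ with $\Lambda_0=\Lambda_0(\varepsilon)$ large. For $\Omega=\{M^{\rm loc}1_A>\alpha\}$, Proposition 3 gives
$$\alpha\min(|\Omega|,\Lambda|A|)\le C_\varepsilon\Lambda^{7\varepsilon}|A|.$$
Since $\alpha\Lambda\ge\Lambda^{1/2}>C_\varepsilon\Lambda^{7\varepsilon}$, the minimum is $|\Omega|$. Therefore
$$|\Omega|\lesssim \bar n^{7\varepsilon}\alpha^{-1-14\varepsilon}|A|.$$
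This is a restricted weak-type estimate at the exponent $1+14\varepsilon$. Interpolation with $L^\infty$ gives $\|M^{\rm loc}\|_{p_0\to p_0}\le C_{p_0,\varepsilon}\bar n^{7\varepsilon}$ for $p_0>1+14\varepsilon$.

As $\varepsilon$ is arbitrarily small, Lemma 2 proves both theorems for $1<p<2$. Interpolation with $L^\infty$ gives the remaining $p$. ∎

To prove Proposition 3, we first discretize $t$.

**Lemma 4.** For $\Lambda^{-1}\le s\le1$ there is $\mathcal T\subset[1,2]$ with $\#\mathcal T\lesssim\Lambda^\varepsilon/s$ and
$$\Phi(s)\lesssim1+\Big\|\max_{t\in\mathcal T}T_tG_sf\Big\|_*.$$
Moreover, $\Phi(1)\lesssim\Lambda^\varepsilon$ and $\Phi(0)\le\Phi(\Lambda^{-1})+C$.

*Proof.* Let $r=1+2/\varepsilon$. Split $[1,2]$ into $\lceil\Lambda^\varepsilon/s\rceil$ intervals of equal length $\ell$, and take $r$ equally spaced points in each. Taylor's formula and the equivalence of norms on polynomials of degree less than $r$ give
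$$\sup_{[1,2]}|w|\lesssim\max_{\mathcal T}|w|+\ell^{r-1}\int_1^2|w^{(r)}|.$$
By (1), $\|\partial_t^rT_tG_sf\|_2\lesssim s^{-r}|A|^{1/2}$. By (4), the last term therefore contributes $\lesssim\Lambda^{1/2}\ell^{r-1}s^{-r}\le1$. This proves the first assertion.

The bound on $\Phi(1)$ follows because $\|T_tG_sf\|_*\le2$ for each $t$. Finally, (1) and (3) give
$$\Big\|\sup_{1\le t\le 2}|T_t(\mathrm{Id}-G_s)f|\Big\|_2^2\le Cs|A|.$$
Take $s=\Lambda^{-1}$ and use (4). ∎

For $s>0$, put $h=G_sf$ and define the normalized Fisher information matrix
$$\mathcal J=\frac{s^2}{|A|}\int\frac{\nabla h\otimes\nabla h}{h}.$$

**Lemma 5.** We have $\operatorname{tr}\mathcal J\le2\log\Lambda$. If $u=\nu*h$ for a probability measure $\nu$, then for all $v\in\mathbb R^n$,
$$|s\nabla\log u|^2\le2\log\Lambda,\qquad \int\frac{(v\cdot s\nabla u)^2}{u}\le|A|\,\langle\mathcal Jv,v\rangle.$$

*Proof.* Let $h_0=G_s1_A$, so that $h=h_0+\Lambda^{-1}$. For a standard Gaussian vector $g$, we have $s\nabla h(x)=\mathbb E[g1_A(x+sg)]$. Apply (2) to the law of $g$ conditioned on $x+sg\in A$. This gives
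$$|s\nabla h|^2\le2h_0^2\log(1/h_0)\le2h_0h\log\Lambda.$$
The last inequality is immediate if $h_0\ge1/\Lambda$. Otherwise it follows because $y\log(1/y)$ increases on $(0,1/e)$.

Since $h_0\le h$ and $\int h_0=|A|$, the assertions hold for $h$. They pass to $\nu*h$ by the triangle inequality and Cauchy–Schwarz. ∎

The next proposition is the main estimate. Up to a small power of $\Lambda$, its factor $s$ cancels the number of points in $\mathcal T$.

**Proposition 6.** Let $\Lambda^{-1}\le s\le1$ and $0<b'\le\varepsilon$. Set $N=\lceil3/b'\rceil$, except that $N=1$ in case (a). Put
$$b=\frac{\varepsilon}{4N},\qquad\sigma=s\Lambda^b,\qquad\sigma'=s\Lambda^{b'}.$$
In the symmetric cases let $E=F=\mathbb R^n$. In the general case let $F\subset E$ be subspaces with
$$\dim E\cdot\|P_F\mathcal JP_F\|_{\rm op}\le2\Lambda^\varepsilon\log\Lambda. \tag{6}$$
Let $u=G^{E^\perp}_{\sigma'}(\nu*h)$, where $\nu$ is any probability measure. Then for every $t\in[1,2]$,
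$$|\sigma^{2N}\Delta_F^NT_tu|\le\Lambda^{-\varepsilon}T_tu+r_t,\qquad\|r_t\|_*\lesssim s\Lambda^{6\varepsilon}.$$

Here the implied constant and the required size of $\Lambda$ also depend on $b'$. We use only finitely many values of $b'$, all determined by $\varepsilon$.

*Proof of Proposition 3, assuming Proposition 6.* Fix $s\in[\Lambda^{-1},1]$ and put $E_0=\{0\}$. In the symmetric cases take $J=1$ and $E_1=\mathbb R^n$.

In the general case take $J=1/\varepsilon$. Order an orthonormal eigenbasis of $\mathcal J$ by decreasing eigenvalue. For $1\le j\le J$, let $E_j$ be the span of its first $\min(n,\lfloor\Lambda^{j\varepsilon}\rfloor)$ vectors. Then $E_J=\mathbb R^n$ because $\Lambda\ge n$.

Let $F_j=E_j\cap E_{j-1}^\perp$. In the general case, the eigenvalues of $\mathcal J$ on $F_j$ are at most $\Lambda^{-(j-1)\varepsilon}\operatorname{tr}\mathcal J$. Hence $(E_j,F_j)$ satisfies (6).

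Put $b_{J+1}=\varepsilon$. Working downwards, let $(N_j,b_j)$ be the pair $(N,b)$ that Proposition 6 assigns to $b'=b_{j+1}$. The numbers $\sigma_j=s\Lambda^{b_j}$ increase with $j$. Set $H_j=(\mathrm{Id}-G^{F_j}_{\sigma_j})^{N_j}$ and use the telescoping identity
$$\mathrm{Id}=\prod_{l=1}^J(\mathrm{Id}-H_l)+\sum_{j=1}^JH_j\prod_{l>j}(\mathrm{Id}-H_l).$$
Each $\mathrm{Id}-H_l$ is a linear combination of positive powers of $G^{F_l}_{\sigma_l}$. Also,
$$\mathrm{Id}-G^F_\sigma=-\tfrac12\sigma^2\Delta_F\int_0^1G^F_{\sigma\sqrt\theta}\,d\theta.$$
Consequently $h$ is a linear combination, with $O(1)$ terms and bounded coefficients, of functions of the forms
$$\nu*G_{\sigma_1}f\qquad\text{and}\qquad\sigma_j^{2N_j}\Delta_{F_j}^{N_j}G^{E_j^\perp}_{\sigma_{j+1}}(\nu*h).$$
The probability measures $\nu$ do not depend on $t$.

Apply $T_t$, and use Proposition 6 at each $t\in\mathcal T$. Bound the maximum of the remainders by their sum. Lemma 4 and (5) give
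$$\Phi(s)\lesssim1+\Phi(s\Lambda^{b_1})+\Lambda^{-\varepsilon}\Phi(s)+\frac{\Lambda^\varepsilon}{s}\cdot s\Lambda^{6\varepsilon}.$$
Since $\Lambda$ is large, the third term can be absorbed. Thus
$$\Phi(s)\lesssim\Phi(s\Lambda^{b_1})+\Lambda^{7\varepsilon}.$$
Starting from $s=\Lambda^{-1}$, we reach a scale at least $1$ after $\lceil1/b_1\rceil=O(1)$ steps. The last two assertions of Lemma 4 finish the proof. ∎

## 4. Proof of Proposition 6 in the general case

We may assume $F\ne\{0\}$. Let $k=\dim E$, so that $k\le n\le\Lambda$.

### Step 1. Random transport maps

Let $Z'\sim\mu$, and let $g,g'$ be standard Gaussian vectors in $E$, with $Z,Z',g,g'$ independent. Put
$$Y=P_EZ'+\Lambda^{-1}g.$$
Let $\mu_y$ be the conditional law of $Z'$ given $Y=y$. Let $B_y$ be the Brenier map from $\mu$ to $\mu_y$, chosen jointly measurably. Since Gaussians maximize entropy for a given covariance,
$$\mathbb E\,\mathrm{KL}(\mu_Y\|\mu)=I(Z';Y)\le\tfrac k2\log(1+\Lambda^2). \tag{7}$$
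The pair $(B_Y(Z),Y)$ has the same law as $(Z',Y)$. By (1), for fixed $\xi$ and $r$,
$$\|\xi\cdot Y\|_r+\|\xi\cdot B_Y(Z)\|_r\le C_r|\xi|,\qquad
\|\xi\cdot(B_Y(Z)-Y)\|_r\le C_r\Big(|P_{E^\perp}\xi|+\frac{|\xi|}\Lambda\Big). \tag{8}$$

Next we construct a subgaussian function of $Y$ that is dual to $Y$. Put
$$Y'=Y+g',\qquad V(y)=\operatorname{Cov}(Y\mid Y'=y),\qquad \Sigma=\mathbb EV(Y').$$
The Brascamp–Lieb variance inequality gives $V\le\mathrm{Id}$. Moreover, $V$ is the Jacobian of $y\mapsto\mathbb E[Y\mid Y'=y]$. For a unit vector $v\in E$, Klartag's inequality for $Y'$ gives
$$1\le\operatorname{Var}(v\cdot Y)=\langle\Sigma v,v\rangle+\operatorname{Var}\mathbb E[v\cdot Y\mid Y']\le(1+C\log 2k)\langle\Sigma v,v\rangle.$$
Therefore
$$1\le K:=\|\Sigma^{-1}\|_{\rm op}\lesssim\log\Lambda. \tag{9}$$

Define
$$\varphi(Y)=\Sigma^{-1}\,\mathbb E\big[\,\mathbb E[g'\mid Y']\,\big|\,Y\big].$$
By Jensen's inequality, $\varphi(Y)$ is $K$-subgaussian. Since $Y=Y'-g'$ and $\operatorname{Cov}(g'\mid Y')=V(Y')$,
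$$\mathbb E\big[\mathbb E[g'\mid Y']\otimes Y\big]=\mathrm{Id}-(\mathrm{Id}-\Sigma)=\Sigma.$$
Thus $\psi=P_F\varphi$ is $K$-subgaussian and satisfies
$$\mathbb E[(\xi\cdot\psi(Y))(\xi\cdot Y)]=|P_F\xi|^2. \tag{10}$$

### Step 2. An operator identity with negligible error

Let $\eta=s\Lambda^{-b}$ and $q=\lceil3/b\rceil$. Choose real numbers $c_0,\dots,c_q$ with $\sum_jc_jP(j)=P'(0)$ for all polynomials $P$ of degree at most $q$. On the real line, $d(x)=\sum_jc_je^{-ijx}$ satisfies
$$d(0)=0,\qquad|d(x)-d(x')|\lesssim|x-x'|,\qquad|d(x)+ix|\lesssim|x|^{q+1}. \tag{11}$$
For $v\in\mathbb R^n$ set
$$D_vw(x)=\eta^{-1}\sum_jc_jw(x-j\eta v).$$
This operator has symbol $\eta^{-1}d(\eta\,v\cdot\xi)$, so it approximates $-\partial_v$.

For fixed $z$, define the following commuting operators, with expectation over $Y$ only:
$$L=\mathbb E\,D_{\psi(Y)}D_Y,\qquad L_z=\mathbb E\,D_{\psi(Y)}D_{B_Y(z)},\qquad L_z'=-\mathbb E\,\partial_{\psi(Y)}D_{B_Y(z)}.$$
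Let $Q_z=\sum_{i=0}^{N-1}L^{N-1-i}(L-L_z)^i$. Since $L^N-(L-L_z)^N=L_zQ_z$,
$$\Delta_F^N=L_z'Q_z+\mathcal E_z,\qquad \mathcal E_z=(\Delta_F^N-L^N)+(L-L_z)^N+(L_z-L_z')Q_z.$$
Consequently
$$\Delta_F^NT_tu(x)=\mathbb E\,(L_Z'Q_Zu)(x-tZ)+\mathbb E\,(\mathcal E_Zu)(x-tZ). \tag{12}$$

Fix $\xi$, and write $[\,\cdot\,]$ for the $L^N(\mu(dz))$ norm of an operator's symbol at $\xi$. By (8), (10), (11) and the inequalities of Jensen and Hölder,
$$\begin{aligned}
{}[L]+[L_z]&\lesssim K|\xi|^2,\\
[L-\Delta_F]+[L_z-L_z']&\lesssim K^{q+1}|\xi|^2(\eta|\xi|)^q,\\
[L-L_z]&\lesssim K|\xi|\big(|P_{E^\perp}\xi|+|\xi|/\Lambda\big).
\end{aligned}$$
The last term of (12) is therefore a Fourier multiplier applied to $u$. Its symbol is bounded by a constant times
$$K^{N+q}\Big(|\xi|^{2N}(\eta|\xi|)^q+|\xi|^N\big(|P_{E^\perp}\xi|+|\xi|/\Lambda\big)^N\Big).$$

This operator annihilates constants. The Fourier transform of $u-\Lambda^{-1}$ is bounded by
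$$e^{-s^2|\xi|^2/2}\,e^{-\sigma'^2|P_{E^\perp}\xi|^2/2}\,|\widehat{1_A}(\xi)|.$$
Recall that $bq\ge3$, $b'N\ge3$ and $2bN=\varepsilon/2$. Plancherel's theorem and (9) give
$$\big\|\sigma^{2N}\mathbb E(\mathcal E_Zu)(\cdot-tZ)\big\|_2\lesssim K^{N+q}\Lambda^{2bN}\big(\Lambda^{-bq}+\Lambda^{-b'N}\big)|A|^{1/2}\lesssim\Lambda^{-2}|A|^{1/2}.$$
By (4), this term has $*$-norm $\lesssim\Lambda^{-3/2}\le s$. We include it in $r_t$.

### Step 3. The entropy gain

Expand $L_z'Q_z$ into products of $N$ factors. Represent the factors using independent copies $Y_1,\dots,Y_N$ of $Y$, independent of $Z$, with $Y_1$ belonging to $L_z'$.

Then $\sigma^{2N}\mathbb E(L_Z'Q_Zu)(x-tZ)$ is a linear combination of $O(1)$ functions
$$\Theta(x)=\mathbb E\big[\psi(Y_1)\cdot s\nabla u(x-W-S)\big],$$
where
$$W=tZ+\sum_{i=1}^N\eta_iB_{Y_i}(Z),\qquad S=\sum_{i=2}^N\big(\eta_i'Y_i+\eta_i''\psi(Y_i)\big).$$
Here $\eta_i,\eta_i',\eta_i''\in[0,q\eta]$ are deterministic. The coefficients of the linear combination are
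$$\lesssim\sigma^{2N}\eta^{1-2N}s^{-1}=\Lambda^{(4N-1)b}\le\Lambda^\varepsilon. \tag{13}$$

Put $\mathbf Y=(Y_2,\dots,Y_N)$. Since $S$ is a function of $\mathbf Y$, we may replace $\psi(Y_1)$ in $\Theta$ by
$$a=\mathbb E[\psi(Y_1)\mid W,\mathbf Y]\in F.$$

We now show that $a$ is small. The argument is a subspace version of the Cover–Zhang bound on the entropy of a sum [7].

Let $\widetilde W=W/(t+\sum\eta_i)$. Given all the $Y_i$, this vector is the image of $Z$ under a convex combination of the identity and the maps $B_{Y_i}$. The weight of $B_{Y_i}$ is at most $\eta_i$. Mutual information is at most the average relative entropy with respect to any fixed reference measure. Hence Lemma 1 and (7) give
$$I(Y_1;W\mid\mathbf Y)\le\mathbb E\,\mathrm{KL}\big(\operatorname{law}(\widetilde W\mid Y_1,\mathbf Y)\,\big\|\,\mu\big)\lesssim\eta k\log\Lambda.$$
Apply (2) to the conditional law of $Y_1$ given $(W,\mathbf Y)$. Since $Y_1$ is independent of $\mathbf Y$,
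$$\mathbb E|a|^2\le2K^2I(Y_1;W\mid\mathbf Y)\lesssim K^2sk\log\Lambda. \tag{14}$$
As $a\in F$, hypothesis (6) cancels the factor $k$. Together with (9), this gives
$$\mathbb E\langle\mathcal Ja,a\rangle\lesssim s\Lambda^{2\varepsilon}. \tag{15}$$

Take $\kappa=\Lambda^{-3\varepsilon}$, and apply $|y|\le\kappa+y^2/\kappa$ to $y=a\cdot s\nabla\log u$. We obtain
$$|\Theta(x)|\le\kappa\,\mathbb Eu(x-W-S)+\kappa^{-1}\,\mathbb E\Big[\frac{(a\cdot s\nabla u)^2}{u}(x-W-S)\Big]. \tag{16}$$
Integration in $x$ removes the random translation. By Lemma 5 and (15), the last term has $L^1$ norm $\lesssim s\Lambda^{5\varepsilon}|A|$.

### Step 4. Stability under small translations

It remains to compare $\mathbb Eu(x-W-S)$ with $T_tu(x)$. Let $U=W+S-tZ$. By (8) and the subgaussian bound on $\psi$,
$$\mathbb E|\theta\cdot U|^q\lesssim(K\eta|\theta|)^q\qquad(\theta\in\mathbb R^n).$$
For $y,y'\ge0$ we have $(y-2y')_+\lesssim|y^{1/q}-y'^{1/q}|^q$. Thus, for each fixed vector $v$,
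$$\int\big(u(x-v)-2u(x)\big)_+dx\lesssim\int|v\cdot\nabla u^{1/q}|^q\le\int|v\cdot\nabla\log u|^q\,u.$$
Put $v=U$ and take expectations. Lemma 5 gives $\int|s\nabla\log u|^qu\le(2\log\Lambda)^{q/2}|A|$. Hence
$$\big\|\big(\mathbb Eu(\cdot-W-S)-2T_tu\big)_+\big\|_1\lesssim K^q\Lambda^{-bq}(\log\Lambda)^{q/2}|A|\lesssim\Lambda^{-2}|A|.$$

Combining this with (12), (13), (16) and Step 2 yields
$$|\sigma^{2N}\Delta_F^NT_tu|\le C\Lambda^{-2\varepsilon}T_tu+r_t,\qquad\|r_t\|_*\lesssim s\Lambda^{6\varepsilon}.$$
For large $\Lambda$ we have $C\Lambda^{-2\varepsilon}\le\Lambda^{-\varepsilon}$. This proves Proposition 6 in the general case, and hence Theorem 1. ∎

## 5. Proof of Proposition 6 in the symmetric cases

Now $E=F=\mathbb R^n$, and $\Lambda$ is unrelated to $n$.

**Case (b).** In Section 4, the assumptions $n\le\Lambda$ and (6) were used only to prove (9) and (15). We prove these two estimates directly.

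The symmetric matrix $\Sigma$ commutes with $\Gamma$, so it is scalar by irreducibility. Write $\mathcal H$ for differential entropy. By the Klartag–Lehec theorem, the density of $Y$ is at most $C^n$. Therefore
$$\tfrac12\log\det(2\pi e\Sigma)\ge\mathcal H(Y\mid Y')=\mathcal H(Y)-I(Y;Y')\ge-n\log C-\tfrac n2\log3.$$
Hence $K\lesssim1$, which gives (9).

For $\gamma\in\Gamma$ we have $\mu_{\gamma y}=\gamma_\#\mu_y$ and $\varphi(\gamma y)=\gamma\varphi(y)$. Uniqueness of the Brenier map gives $B_{\gamma y}=\gamma B_y\gamma^{-1}$ almost everywhere. Thus the joint law of $(Y_1,\dots,Y_N,W)$ is $\Gamma$-invariant. It follows that $\mathbb E[a\otimes a]$ commutes with $\Gamma$ and is also scalar. By (14) and Lemma 5,
$$\mathbb E\langle\mathcal Ja,a\rangle=\operatorname{tr}\mathcal J\cdot\frac{\mathbb E|a|^2}{n}\lesssim s\log^2\Lambda.$$
This gives (15).

**Case (a).** Here $N=1$ and $\sigma^2=s^2\Lambda^{\varepsilon/2}$. Put $s'=s/\sqrt2$ and $u_0=\nu*G_{s'}f$. Let $g$ be a standard Gaussian vector independent of $Z$, and set
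$$W=tZ+s'g,\qquad a=\mathbb E[g\mid W].$$
Then $T_tu(x)=\mathbb Eu_0(x-W)$. Gaussian integration by parts gives
$$s'^2\Delta T_tu(x)=-\mathbb E[a\cdot s'\nabla u_0(x-W)].$$
If $w$ denotes the density of $W$, then $a=-s'\nabla\log w(W)$.

Let $v$ be a unit $(-1)$-eigenvector of a reflection in $\Gamma$. Along every line parallel to $v$, the function $w$ is log-concave and symmetric about $v^\perp$. Since the density of $v\cdot W$ is bounded by an absolute constant,
$$\mathbb E|a\cdot v|=s'\int|\partial_vw|=2s'\int_{v^\perp}w\lesssim s.$$
Split according to whether $|g\cdot v|\le\log\Lambda$, and use Cauchy–Schwarz on the complementary event. This gives
$$\mathbb E(a\cdot v)^2=\mathbb E[(a\cdot v)(g\cdot v)]\lesssim s\log\Lambda+\Lambda^{-1}\lesssim s\log\Lambda.$$
The matrix $\mathbb E[a\otimes a]$ commutes with the reflection, so $v$ is one of its eigenvectors. Such vectors span $\mathbb R^n$. Hence $\|\mathbb E[a\otimes a]\|_{\rm op}\lesssim s\log\Lambda$.

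Argue as in (16), using Lemma 5 at scale $s'$. We get
$$|s'^2\Delta T_tu|\le\Lambda^{-2\varepsilon}T_tu+r,\qquad\|r\|_1\lesssim s\Lambda^{2\varepsilon}(\log\Lambda)^2|A|.$$
Multiplying by $\sigma^2/s'^2=2\Lambda^{\varepsilon/2}$ proves Proposition 6 in this case. This completes the proof of Theorem 2. ∎
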